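\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\title[Cosystolic expansion for $\Aut(F_n)$]{Cosystolic expansion in every degree for automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every $k$ and all large $n$, the group $\Aut(F_n)$ has a form of higher property $T$ over the integers and over finite fields. On every cover of a classifying space with finite skeleta, small cochains of degree at most $k$ satisfy a linear coboundary inequality, with a constant independent of the cover and of the coefficients. This implies that the finite covers associated with $\Aut(F_n)$ and $\Out(F_n)$ are cosystolic expanders over every abelian group, and topological expanders, in dimension $k$.
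\end{abstract}
\maketitle

\section{Introduction}

If a group has Kazhdan's property $T$, then the Schreier graphs of all its subgroups satisfy one and the same isoperimetric inequality. Higher versions of property $T$ extend this rigidity from vertices to cells of any dimension. Bader--Sauer \cite{BS23} define property $(T_k)$ by the vanishing of cohomology up to degree $k$ in all unitary representations without invariant vectors, and prove that $\mathrm{SL}_N(\Z)$ has $(T_{N-2})$. Br\"uck--Hughes--Kielak--Mizerka \cite{BHKM} showed that this is sharp for $N=3,4$.

Unitary coefficients control real cochains on covers. The geometric applications, such as Gromov's overlap theorem and waist inequalities \cite{Gro}, require cochains with values in $\Z$ or $\mathbb F_2$. For Kazhdan groups, Bader--Sauer \cite{BS24} obtained integral coboundary inequalities on finite covers in degrees $0$ and $1$; see also \cite{HL}. Their argument uses total unimodularity, which fails in higher degrees. Their survey \cite{BS25} raises the relation between real, integral and mod $p$ expansion, and it names $\Aut(F_n)$ as a candidate for higher property $T$ outside the world of lattices. We establish integral and mod $p$ expansion for these groups in every degree.

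A \emph{discrete norm} on an abelian group is a symmetric subadditive function with $|0|=0$ and $|a|\geqslant1$ for $a\neq0$. Examples are the absolute value on $\Z$ and the \emph{Hamming norm}, which is $1$ on all non-zero elements. Let $B$ be a classifying CW-complex for a group $G$, with finite skeleta, and let $B_H$ be the cover belonging to a subgroup $H$. For a $\Z H$-module $A$ with an invariant discrete norm, $C^j_c(B_H;A)$ denotes the finitely supported cellular cochains, and $|c|$ is the sum of the norms of the values of $c$.

\begin{thm}\label{main}
For every $k$ there is $n_k$ with the following property. Let $G=\Aut(F_n)$ with $n\geqslant n_k$, and let $B$ be as above. Then there is $K>0$ such that for all $H\leqslant G$, all $A$, all $j\leqslant k$ and every $c\in C^j_c(B_H;A)$ with $|c|\leqslant [G:H]/K$, some $b\in C^{j-1}_c(B_H;A)$ satisfies
\[
|b|\leqslant K|c|\qquad\text{and}\qquad |c-db|\leqslant K|dc|.
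\]
For Hamming norms the same holds with $G=\Out(F_n)$.
\end{thm}

\begin{cor}\label{cor}
Let $G$ be $\Aut(F_n)$ or $\Out(F_n)$ with $n\geqslant n_k$, and use Hamming norms. There is $K'>0$ such that the following hold for all $H$ and $A$.
\begin{enumerate}
\item If $[G:H]<\infty$, then every cocycle on $B_H$ of degree at most $k$ that is not a coboundary is non-zero on at least $[G:H]/K'$ cells. Every cochain $c$ of degree less than $k$ is within distance $K'|dc|$ of a cocycle.
\item If $[G:H]=\infty$, then $H^j(G;\Z G\otimes_{\Z H}A)=0$ for $j\leqslant k$.
\item If $[G:H]<\infty$ and the $k$-skeleton of $B$ is simplicial, then for every continuous map $B_H^{(k)}\to\mathbb R^k$ some point lies in the images of at least $[G:H]/K'$ of the $k$-simplices.
\end{enumerate}
\end{cor}

Part (1) says that the finite covers are \emph{cosystolic expanders}, and part (3) that they are \emph{topological expanders}. The group $\Aut(F_n)$ has infinitely many alternating or symmetric quotients \cite{Gil}. These finite groups therefore act freely, with boundedly many orbits of cells, on bounded-degree expanders of both kinds in dimension $k$.

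The corollary should be compared with the work of Kaufman--Kazhdan--Lubotzky \cite{KKL} and Evra--Kaufman \cite{EK}, who derive cosystolic expansion from expansion of links and apply this to quotients of Bruhat--Tits buildings. General coefficients are treated in \cite{KM,DD}, and further bounded-degree examples appear in \cite{KO,OAI}. No complex with suitable links is known for $\Aut(F_n)$, and we make no use of links. Recent results on higher property $T$ concern lattices and real or complex coefficients \cite{BBBS,Mar}.

The smallness of $c$ is needed, as constant $0$-cochains show. So is some relation between $n$ and $k$, since $H^{2n-2}(\Aut(F_n);\Z\Aut(F_n))\neq0$. We do not compute $n_k$. Our only analytic input is the quantitative property $T$ of Kaluba--Kielak--Nowak \cite{KKN}. A different proof of property $T$ in large rank is given in \cite{FFSS}.

\medskip
The proof has three steps. First we construct a resolution whose cells involve boundedly many letters, and show that suitable pairs of subgroups have exponentially independent invariant vectors. Next we use Auter space to move cells into such independent positions at polynomial cost. This makes every cocycle cohomologous to a random one that is spread evenly over the cover. Finally we take several independent copies of the random cocycle. If the original cocycle is small, they rarely overlap, and a majority vote patches them into a smaller cocycle.

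The independence statement is a quantitative relative of Olshanski's analysis of infinite-dimensional classical groups \cite{Ols}. The induction on the degree is modelled on homological stability, the compactness arguments follow \cite{BS23,BS24}, and the passage from small cochains to cosystolic expansion is that of \cite{KKL}.

\section{A chain complex for $\Aut(F_n)$}

For a finite ordered set $S$ of \emph{letters}, let $F_S$ be the free group on $S$ and put $G_S=\Aut(F_S)$. For $U\subseteq S$ we regard $G_U$ as the subgroup of $G_S$ that preserves $F_U$ and fixes the other letters. The \emph{Nielsen generators} are the automorphisms $x\mapsto xy^{\pm1}$, $x\mapsto y^{\pm1}x$ and $x\mapsto x^{-1}$, for distinct letters $x,y$. Degrees are always at most some fixed integer, and \emph{bounded} means bounded in terms of that integer.

\subsection{Cells with bounded support}

\begin{lemma}\label{coset}
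For every $q$, the nerve of the cosets $gG_{S\setminus\{i\}}$, where $g\in G_S$ and $i\in S$, is $q$-connected once $|S|$ is large.
\end{lemma}
\begin{proof}
Put $n=|S|$. The complex $\mathrm{SB}_n$ of split partial bases has as vertices the pairs $(x,D)$ with $F_S=\langle x\rangle*D$. Vertices span a simplex if they arise from a single basis. The connectivity of $\mathrm{SB}_n$ tends to infinity with $n$ \cite[Section 5.2]{RWW}, and the link of a $p$-simplex is $\mathrm{SB}_{n-p-1}$. So its $(q+1)$-skeleton is Cohen--Macaulay for large $n$.

Sending $gG_{S\setminus\{i\}}$ to $(g(i),g(F_{S\setminus\{i\}}))$ identifies the simplices of the nerve with the simplices of $\mathrm{SB}_n$ whose vertices are injectively labelled by $S$. The preimage of a closed $p$-simplex is the $(p+1)\times n$ chessboard complex, which is $(p-1)$-connected for $n\geqslant 2p+1$ \cite{BLVZ}. Apply Quillen's fibre theorem \cite[Theorem 9.1]{Qui} to the $(q+1)$-skeleta.
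\end{proof}

\begin{prop}\label{res}
There are free $\Z G_S$-resolutions $P(S)$ of $\Z$ with distinguished bases, whose elements $\tau$ we call \emph{cells}, and subsets $\supp\tau\subseteq S$, such that:
\begin{enumerate}
\item for $U\subseteq S$, the complex $P(U)$ is the $\Z G_U$-span of the cells supported in $U$, compatibly with order-preserving relabellings;
\item in each degree there are only finitely many cells up to relabelling.
\end{enumerate}
In particular, supports have bounded size, and the number of cells in a given degree is polynomial in $|S|$.
\end{prop}
\begin{proof}
Let $P(\emptyset)=\Z$, and induct on $|S|$. The cells with support properly contained in $S$ span a free $\Z G_S$-complex $P'$ of finite type. It is the sum of the subcomplexes induced from the $P(S\setminus\{i\})$. The intersection of those with $i\in I$ is induced from $P(S\setminus I)$, so it resolves $\Z[G_S/G_{S\setminus I}]$. By Mayer--Vietoris, $P'$ has the homology of the nerve in Lemma \ref{coset}.

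Since $G_S$ is of type $\mathrm{FP}_\infty$ \cite{CV}, we can complete $P'$ to a resolution by adding finitely many cells in each degree. We give these support $S$. By Lemma \ref{coset}, no cells are needed in a given degree once $|S|$ is large.
\end{proof}

The \emph{size} of a chain is the number of terms $\pm g\tau$ needed to write it. The size of a linear map is the largest size of its values on the cells of the degrees under consideration.

\subsection{Natural maps}\label{natural}
We use acyclic models in the following form. Let $Q(U)$ be augmented $\Z G_U$-complexes with vanishing reduced homology in degrees at most $k$, and with compatible $G_{U'}$-linear maps $Q(U')\to Q(U)$ for $U'\subseteq U$. Then there are augmentation-preserving $G_U$-linear chain maps $P(U)\to Q(U)$ in degrees at most $k+1$ that are natural in $U$. Any two such families are naturally homotopic in degrees at most $k$.

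Indeed, one chooses the value on a cell $\tau$ in $Q(\supp\tau)$, by induction on the dimension. In our applications this choice involves boundedly many letters and depends only on their relative order. We make it once for each order type, so only finitely many values occur up to relabelling.

\begin{lemma}\label{push}
Let $T\subseteq N$, and let $a$ be a word of length at most $\ell$ in the Nielsen generators of $G_T$, where $\ell\geqslant 1$.
\begin{enumerate}
\item The inclusion $P(N\setminus T)\to P(N)$ is $G_{N\setminus T}$-linearly homotopic to multiplication by $a$, through a homotopy of size $O(\ell)$.
\item There is a $G_N$-linear chain endomorphism $\Phi_a$ of $P(N)$ that is multiplication by $a$ on $P(N\setminus T)$ and maps every $P(U)$ into $P(U\cup T)$. It is homotopic to the identity, and both the map and the homotopy have size $O(\ell)$.
\item Let $\Phi$ be a composite of maps $\Phi_{a_r}$ for disjoint sets $T_r$, and let $\Phi^{(r)}$ be the composite with the $r$th factor omitted. If $\supp\tau\cap T_r=\emptyset$, then $\Phi\tau=a_r\Phi^{(r)}\tau$.
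\end{enumerate}
\end{lemma}
\begin{proof}
Let $s$ be a Nielsen generator involving the set of letters $T_s$. For $U$ disjoint from $T_s$, choose natural homotopies $h_s\colon P(U)\to P(U\cup T_s)$ with $\partial h_s+h_s\partial=s-1$. For $a=s_1\cdots s_l$, the map $h_a=\sum_i s_1\cdots s_{i-1}h_{s_i}$ proves (1).

Define a $G_N$-linear map $h$ by $h\tau=h_a\tau$ if $\supp\tau$ misses $T$, and $h\tau=0$ otherwise. Then $\Phi_a=\id+\partial h+h\partial$ proves (2). In (3), the factors applied before the $r$th keep $\tau$ inside $P(N\setminus T_r)$, and those applied afterwards are $G_N$-linear.
\end{proof}

\section{Independence of invariant vectors}

In a unitary representation, $\Pi_\Gamma$ denotes the orthogonal projection onto the vectors fixed by a subgroup $\Gamma$, and $\Pi_T=\Pi_{G_T}$. By \cite{KKN}, the Laplacian of the index-two subgroup $\mathrm{SAut}(F_n)$, with respect to the Nielsen transvections, has spectral gap at least a constant times $n$ for large $n$. Hence there is $C$ such that, for large $n=|N|$ and every unitary representation of $G_N$,
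\begin{equation}\label{gap}
\|v-\Pi_Nv\|\leqslant n^C\max_s\|sv-v\|,
\end{equation}
where $s$ runs over the Nielsen generators. It follows that a lazy random walk on these generators, of suitable polynomial length, has an averaging operator within $e^{-n}$ of $\Pi_N$.

\begin{prop}\label{indep}
Let $E$ be a finitely generated free group with splittings
\[
E=E_1*D_1=E_2*D_2=E_1*E_2,
\]
such that $D_1\cup D_2$ generates $E$. Let $Y$ be a set of $t$ further letters, let $G=\Aut(E*F_Y)$, and let $K_i\leqslant G$ be the copy of $\Aut(D_i*F_Y)$ that fixes $E_i$ pointwise. There is $\epsilon>0$ such that, for large $t$ and every unitary representation of $G$,
\[
\|\Pi_{K_1}\Pi_{K_2}-\Pi_G\|\leqslant e^{-\epsilon t}.
\]
\end{prop}
\begin{proof}
We may assume $\Pi_G=0$. Let $v$ be a unit vector fixed by $K_2$. We write $\approx$ for equality up to an error that is exponentially small in $t$, uniformly in the representation, and say that $s$ \emph{nearly fixes} $u$ if $su\approx u$. Polynomially many such errors may be added. Fix bases of the $E_i$ and $D_i$. Split $Y$ into parts of nearly equal size, their number depending only on $E$, so that each average below has parts of its own.

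\emph{Step 1.} For $e\in E$ and $\alpha\subseteq Y$, let $\rho_{e,\alpha}$ send $y\mapsto ye$ for $y\in\alpha$ and fix $E$ and the other letters. For a part $I$, let $R_{e,I}$ be the average of $\rho_{e,\alpha}$ over all $\alpha\subseteq I$. Suppose that $\|u\|\leqslant1$ and that the Nielsen generators of $G_Y$ nearly fix $u$. We claim that for $y\in J\subseteq Y$ with $|J|\leqslant2$,
\begin{equation}\label{coins}
R_{e,I}u\approx R_{e,I\setminus J}u\approx\rho_{e,y}R_{e,I\setminus J}u .
\end{equation}

By \eqref{gap} we may assume that $G_Y$ fixes $u$. The automorphism $\rho_{e,\beta}^{-1}\rho_{e,\alpha}$ multiplies the letters of $\alpha\setminus\beta$ by $e$ and those of $\beta\setminus\alpha$ by $e^{-1}$. If $y$ and $y'$ are multiplied by the same element, then $y'y^{-1}$ is fixed. So whenever both differences are non-empty, this automorphism is $G_Y$-conjugate to the one given by $y_1\mapsto y_1e$ and $y_2\mapsto y_2e^{-1}$. For independent random $\alpha$ and $\beta$, this fails with exponentially small probability. All inner products among the three vectors in \eqref{coins} thus nearly equal one number, which proves the claim.

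Consequently $R_{e,I}u$ is nearly fixed by every $\rho_{e,y}$. It is also nearly fixed by any $s$ that nearly fixes $u$ and commutes with $\rho_{e,y}$ for all but two letters $y$. This includes the Nielsen generators of $G_Y$, so the construction can be iterated.

\emph{Step 2.} Let $R_1$ be the product of such averages over the basis of $D_1$, and $R_2$ the product over the basis of $E_2$. They commute. Put $u=R_1v$. By Step 1, $u$ is nearly fixed by $\rho_{e,y}$ for $e$ in the bases of $D_1$ and $D_2$. These generate $E$, so $R_2u\approx u$. Likewise $R_2v$ is nearly fixed by $\rho_{e,y}$ for $e$ in the bases of $E_2$ and $D_2$, so $R_1R_2v\approx R_2v$. Therefore $u\approx R_2v$.

By Step 1 again, $u$ is nearly fixed by the Nielsen generators of $K_2$ and by the $\rho_{e,y}$ with $e$ in the basis of $E_2$. By Nielsen reduction, these elements generate the pointwise stabiliser of $E_2$. The same holds with $Y$ replaced by any non-empty subset. So $u$ is nearly fixed by any given automorphism that fixes $E_2$ pointwise and involves a fixed number of letters of $Y$, uniformly under permutations of $Y$.

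\emph{Step 3.} Let $x_1,\dots,x_p$ be the basis of $D_1$ and $x'_1,\dots,x'_p$ that of $E_2$; both groups are complements of $E_1$. For $w\in (F_Y)^p$, let $\lambda_w$ send $x_i\mapsto x_iw_i$ and let $\lambda'_w$ send $x'_i\mapsto x'_iw_i$, both fixing $E_1$ and $Y$. Let $w_i$ be the increasing product of a uniformly random subset of a part $I_i$, independently for each $i$. Let $\Lambda$ and $\Lambda'$ be the averages of $\lambda_w$ and $\lambda_w'$.

For two independent samples $w$ and $\bar w$, except with exponentially small probability, each $\bar w_i^{-1}w_i$ contains exactly once some letter that occurs in none of the others. These $p$ words are then part of a basis of $F_Y$. For a tuple $\mathbf y$ of distinct letters we obtain
\[
\|\Lambda u\|^2\approx\langle\lambda_{\mathbf y}u,u\rangle,\qquad
\|\Lambda' u\|^2\approx\langle\lambda'_{\mathbf y}u,u\rangle .
\]
A basis of $E$ together with the elements $\lambda_{\mathbf y}(x'_i)$ generates $E*F_{\mathbf y}$, since the group they generate contains $\lambda_{\mathbf y}(E)$. Counting ranks shows that it is a basis. So there is an automorphism $h$ of $E*F_{\mathbf y}$ that fixes $E$ and sends $\lambda_{\mathbf y}(x_i')$ to $\lambda'_{\mathbf y}(x'_i)$. Both $h$ and $(\lambda'_{\mathbf y})^{-1}h\lambda_{\mathbf y}$ fix $E_2$ pointwise. Step 2 now gives $\|\Lambda u\|^2\approx\|\Lambda'u\|^2$.

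\emph{Step 4.} The inner product argument for \eqref{coins} applies to $\Lambda'$, using the observation on bases from Step 3. It shows that $\Lambda'u$ barely changes when two letters are removed from the parts, and that it is nearly fixed by each move $x'_i\mapsto x'_iy$.

Use the basis of $E_2*E_1*F_Y$, and let $s$ be a Nielsen generator that alters a letter outside $E_2$. Remove the letters involved in $s$ from the parts. Then $(\lambda'_w)^{-1}s\lambda'_w$ is a product of at most $t+1$ generators of the same kind, and so it nearly fixes $u$. Hence $s$ nearly fixes $\Lambda'u$.

These two kinds of moves yield the transposition of $x=x'_i$ and $y$:
\[
(x,y)\to(x,x^{-1}y)\to(y,x^{-1}y)\to(y,x^{-1})\to(y,x).
\]
So all Nielsen generators of $G$ nearly fix $\Lambda'u$, and \eqref{gap} gives $\Lambda'u\approx0$. Since $\Lambda$ and $R_1$ are averages of elements of $K_1$, we conclude that $\|\Pi_{K_1}v\|\leqslant\|\Lambda R_1v\|\approx0$.
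\end{proof}

\begin{cor}\label{overlap}
There is $\epsilon>0$ such that, for disjoint sets $T,U,U'$ with $|T|$ large,
\[
\|\Pi_{T\cup U}\Pi_{T\cup U'}-\Pi_{T\cup U\cup U'}\|\leqslant|U||U'|e^{-\epsilon|T|}.
\]
\end{cor}
\begin{proof}
For singletons this is Proposition \ref{indep} with $E$ of rank two. In general, add letters one at a time, using $\Pi_{T\cup U'\cup\{x\}}=\Pi_{T\cup U'}\Pi_{T\cup U'\cup\{x\}}$ and taking adjoints.
\end{proof}

\section{Moving cells into general position}

Fix $k$, put $L=(k+2)^2$, and call $1,\dots,L$ \emph{colours}. To each letter $i$ and colour $r$ we attach two new letters $z_{r,i}$ and $z'_{r,i}$ of that colour. For a set $U$ of letters, let $Z(U)$ consist of all the letters attached to it, and put
\[
\hat U=U\sqcup Z(U),\qquad Z_r(U)=\{z_{r,i}\mid i\in U\}.
\]
We call $g\in G_{\hat U}$ \emph{$r$-generic} if
\[
F_{\hat U}=F_U*g\big(F_{\hat U\setminus Z_r(U)}\big)\quad\text{and}\quad F_{\hat U}=\langle Z(U),\,g(Z_r(U))\rangle .
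\]
These are the hypotheses of Proposition \ref{indep} for the splitting $F_U*F_{Z(U)}$ and the $g$-image of $F_{\hat U\setminus Z_r(U)}*F_{Z_r(U)}$.

\begin{prop}\label{generic}
There are elements $a_i\in G_{\widehat{\{i\}}}$, generic for every colour, such that the following holds with $a_U=\prod_{i\in U}a_i$. For every $S$ and every order on $\hat S$, there is a $G_S$-linear chain map $f\colon P(S)\to P(\hat S)$ in degrees at most $k+1$ with these properties.
\begin{enumerate}
\item In degrees at most $k$, the map $f$ is $G_S$-linearly homotopic to the inclusion through a homotopy of size $O(|S|)$.
\item For a cell $\sigma$ with support $U$, the chain $f(\sigma)$ is a sum of boundedly many terms $\pm a_{S\setminus U}\,g\tau$. In each of them, for some colour $r$, the element $g\in G_{\hat U}$ is $r$-generic and $\supp\tau\subseteq\hat U\setminus Z_r(U)$.
\end{enumerate}
Up to relabelling, only finitely many elements $a_i$ and $g$ occur.
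\end{prop}

The proof occupies the rest of this section.

\subsection{Points on graphs}
The spine of Auter space is the poset of marked based graphs $\Gamma$ with fundamental group $F_U$, ordered by collapsing forests. It is contractible \cite{HV}. We write $(\tilde\Gamma,o)$ for the based universal cover.

In the interior of the first half of each oriented edge, mark $L$ disjoint closed intervals, one of each colour, at the same positions in all edges. Call them \emph{slots}. Subdivide $\tilde\Gamma$ at one point between any two consecutive slots of an edge. Let $\tilde\Gamma^{r}$ be the result of subdividing further at the endpoints of the slots of colour $r$. Every closed edge of $\tilde\Gamma^r$ meets at most one slot, and no vertex of $\tilde\Gamma^r$ meets a slot of another colour.

Let $\phi=(\Gamma_0\to\dots\to\Gamma_p)$ be a simplex of the spine. Consider cells $\sigma=(\sigma_z)$ of the product
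\[
\prod_{z\in Z(U)}\tilde\Gamma_0^{\,r(z)},
\]
where $r(z)$ is the colour of $z$. A colour $r$ is \emph{parked} in $(\phi,\sigma)$ if there are oriented edges $e_i$ of $\Gamma_0$ and elements $x_i\in F_U$, indexed by $i\in U$, such that:
\begin{itemize}
\item the $e_i$ form the complement of a maximal tree and are not collapsed in $\Gamma_p$;
\item the $x_i$ generate $F_U$;
\item $\sigma_{z_{r,i}}$ and $x_i\sigma_{z'_{r,i}}$ are the first and last endpoint of one lift of the slot of colour $r$ in $e_i$.
\end{itemize}
A parked colour is \emph{clear} if no coordinate of another colour meets a lift of one of these slots.

Divide the colours into $k+2$ groups of $k+2$. Consider the subcomplex of the product on which all colours of at least one group are parked, and let $X(\phi)$ be its $(k+1)$-skeleton. A cell of $X(\phi)$ has at most $k+1$ coordinates that are edges, and each of these obstructs at most one colour. So \emph{every cell of $X(\phi)$ has a clear colour}.

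The reduced homology of $X(\phi)$ vanishes in degrees at most $k$. Indeed, the coordinates of one group range over a product of trees, in which the parked configurations form a non-empty set of vertices. The homology of this pair is free and concentrated in degree $1$. By the K\"unneth formula, the homology of the whole product relative to our subcomplex is concentrated in degree $k+2$.

If $\phi'$ is a face of $\phi$, collapsing induces a cellular map $X(\phi)\to X(\phi')$. Let $\mathcal X(U)$ be the chain complex of the homotopy colimit of these maps, with basis the pairs $(\phi,\sigma)$. Since the spine is contractible, its reduced homology also vanishes in degrees at most $k$. The group $G_U$ acts on it by changing markings.

\subsection{The coset of a configuration}
Let $r$ be clear in $(\phi,\sigma)$. Delete from $\tilde\Gamma_0$ the interiors of all lifts of the slots used by $r$. The component of $o$ is a fundamental domain for $F_U$. Let $x_z\in F_U$ move $\sigma_z$ into it, and put
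\[
E_r=\langle x_zz\mid z\in Z(U)\rangle,\qquad u_{r,i}=z_{r,i}^{-1}\,x_i\,z'_{r,i}.
\]

To interpret these, pick a point $p_z\in\sigma_z$ and join its image in $\Gamma_0$ to the base point by a new edge. The resulting graph has fundamental group $F_{\hat U}$, where $z$ is the path from $o$ to $p_z$ followed by the new edge. The loop $u_{r,i}$ consists of a slot and two new edges. Deleting the open slots used by $r$ leaves a graph with fundamental group $E_r$.

Deleting the slots of all clear colours at once gives a free product decomposition of $F_{\hat U}$. It shows that some $g\in G_{\hat U}$ satisfies
\[
g(z_{r,i})=u_{r,i}\quad\text{and}\quad g\big(F_{\hat U\setminus Z_r(U)}\big)=E_r\qquad\text{for all clear }r.
\]
By the formulae for $E_r$ and $u_{r,i}$, every such $g$ is $r$-generic for every clear $r$. These elements form a coset $gG_W$, where $W$ is the complement in $\hat U$ of the sets $Z_r(U)$ with $r$ clear. Put $P(\phi,\sigma)=gP(W)$, a subcomplex of $P(\hat U)$ with the homology of a point.

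On passing to a term of the boundary of $(\phi,\sigma)$, a clear colour stays clear and keeps its $E_r$ and $u_{r,i}$. So $P(\phi,\sigma)$ can only shrink. The construction is $G_U$-equivariant. Therefore
\[
Q(U)=\bigoplus_{(\phi,\sigma)}(\phi,\sigma)\otimes P(\phi,\sigma)\subseteq\mathcal X(U)\otimes P(\hat U)
\]
is a $G_U$-subcomplex. Filtering by the degree of $(\phi,\sigma)$ shows that it has the homology of $\mathcal X(U)$.

\subsection{Proof of Proposition \ref{generic}}
For $U=\{i\}$, take the graph with one loop and park every colour on it with $x_i=i$. All colours are clear. Let $a_i$ be an element of the corresponding coset, chosen in the same way for all $i$.

For $U'\subseteq U$, add a loop at the base point for each $i\in U\setminus U'$, carrying this standard configuration. This preserves the sets of parked and clear colours. The old coset, multiplied on the left by $a_{U\setminus U'}$, lies in the new one. We obtain compatible $G_{U'}$-linear maps $Q(U')\to Q(U)$. The augmentation of $\mathcal X(U)$ gives maps $Q(U)\to P(\hat U)$. These are natural if $P(\hat U')\to P(\hat U)$ is taken to be multiplication by $a_{U\setminus U'}$.

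Section \ref{natural} now provides natural chain maps $f_U\colon P(U)\to Q(U)\to P(\hat U)$. The map $f=f_S$ satisfies (2).

For (1), fix a word for $a_i$, and let $\Phi_U$ be the composite of the maps $\Phi_{a_i}$ for $i\in U$, in increasing order. By Lemma \ref{push}(3), we have $\Phi_S\sigma=a_{S\setminus U}\Phi_U\sigma$ for a cell $\sigma$ with support $U$. So the $\Phi_U$ form a second natural family $P(U)\to P(\hat U)$, and $f$ is homotopic to $\Phi_S$ through a homotopy of bounded size. The same formula shows that all partial composites have bounded size on $P(S)$. Adding the $|S|$ homotopies from Lemma \ref{push}(2) finishes the proof. \qed

\section{Cohomology with random coefficients}\label{random}

In this section we work with a sequence of the following data:
\begin{itemize}
\item a set $N$ of $n$ letters, with $n\to\infty$;
\item a $G_N$-set $X$ and a $G_N$-module $M=\bigoplus_{x\in X}A_x$, where the $A_x$ have discrete norms and each $g$ maps $A_x$ isometrically onto $A_{gx}$;
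\item a number $w>0$.
\end{itemize}
We suppress the index of the sequence. All objects depend on it, the constants do not, and inequalities are required only for large indices.

\subsection{Spread cochains}
For $c\in\Hom_{G_S}(P_j(S),M)$, put $|c|_x=\sum_\tau|c(\tau)_x|$ and $|c|=\sum_x|c|_x$, where $\tau$ runs over the cells. A \emph{random} cochain is a measurable function with finitely many values on a fixed atomless probability space. Its \emph{profile} is
\[
\varphi_c(x)=\EE\sqrt{|c|_x}.
\]
Profiles are subadditive in $c$. Both $\|\varphi_c\|_1$ and $\|\varphi_c\|_2^2$ are at most $\EE|c|$, by discreteness and by Jensen's inequality respectively. We use the same notation for random elements of $M$.

We call $c$ \emph{moderate} if $\EE|c|\leqslant n^Cw$ for some $C$. For $T\subseteq N$, a moderate $c$ is \emph{$T$-spread} if for every $C$ there are $C'$ and a $G_T$-invariant function $\psi\geqslant0$ on $X$ with
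\[
\|\psi\|_1+\|\psi\|_2^2\leqslant n^{C'}w,\qquad \|(\varphi_c-\psi)_+\|_2^2\leqslant n^{-C}w .
\]
The $T$-spread cochains form a group, which decreases as $T$ grows.

Let $\Theta$ be a random linear map of polynomial size with values in $P(T)$, independent of $c$. Then $\varphi_{c\circ\Theta}$ is at most a positive combination of $G_T$-translates of $\varphi_c$, with polynomial total weight. So composition with $\Theta$ preserves moderate cochains and $T$-spread cochains. In particular, the moderate cochains on $P(S)$ modulo the $S$-spread ones form a complex $\mathcal C^*(S)$. We denote its cohomology by $\mathcal H^*(S)$.

\begin{thm}\label{spread}
We have $\mathcal H^j(N)=0$ for every $j\geqslant0$.
\end{thm}

We apply the previous sections to the representation $\ell^2(X)$. Here $\Pi_T$ averages over finite $G_T$-orbits and vanishes on infinite ones. It preserves positivity and does not increase the $\ell^1$- or the $\ell^2$-norm.

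\begin{lemma}\label{meet}
Suppose that $|T\cap T'|$ is at least a positive constant times $n$. A cochain that is $T$-spread and $T'$-spread is $(T\cup T')$-spread.
\end{lemma}
\begin{proof}
Given $C$, choose $\psi$ for $T$ and $\psi'$ for $T'$, with a common $C'$. Let $\lambda$ be a power of $n$, and put $\psi''=\lambda\Pi_{T\cup T'}\psi$ and $D=\{\psi>\psi''\}$. The set $D$ is $G_T$-invariant and has density at most $1/\lambda$ in every finite $G_{T\cup T'}$-orbit. By Cauchy--Schwarz, $\|\Pi_{T\cup T'}(\psi1_D)\|_2\leqslant\lambda^{-1/2}\|\psi\|_2$. Corollary \ref{overlap} gives
\[
\big\|(\min(\psi,\psi')-\psi'')_+\big\|_2^2\leqslant\langle\psi1_D,\psi'\rangle\leqslant\big(\lambda^{-1/2}+n^2e^{-\epsilon|T\cap T'|}\big)n^{C'}w .
\]
This is at most $n^{-C}w$ if $\lambda$ is a large enough power of $n$. Then $\|(\varphi_c-\psi'')_+\|_2^2\leqslant9n^{-C}w$.
\end{proof}

\subsection{Restriction to a small free factor}

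\begin{lemma}\label{kill}
Let $L=(j+2)^2$ and $|S|\leqslant n/(4L+2)$. The restriction $\mathcal H^j(N)\to\mathcal H^j(S)$ is zero.
\end{lemma}
\begin{proof}
Identify $Z(S)$ with a subset of $N\setminus S$. Choose disjoint sets $Y_1,\dots,Y_L\subseteq N\setminus\hat S$ of size $\lfloor n/2L\rfloor$, and put $T_r=Z_r(S)\cup Y_r$ and $T_0=N\setminus S$. For $0\leqslant r\leqslant L$, let $\omega_r\in G_{T_r}$ be a lazy random walk of polynomial length whose averaging operator $\mu_r$ is exponentially close to $\Pi_{T_r}$. Choose these independently of each other and of a given moderate $j$-cochain $c$.

Let $\Phi=\Phi_{\omega_L}\circ\dots\circ\Phi_{\omega_1}$, and take $f$ from Proposition \ref{generic} with $k=j$. Since $\omega_0$ commutes with $G_S$, the map
\[
\Theta\colon P(S)\to P(N),\qquad\Theta(\sigma)=\omega_0\,\Phi(f(\sigma)),
\]
is $G_S$-linear. By Lemma \ref{push} and Proposition \ref{generic}(1), it is homotopic to the inclusion through a homotopy $h$ of polynomial size. The restriction of $c$ therefore differs from $c\circ\Theta$ by $d(c\circ h)+dc\circ h$. If $dc$ is $N$-spread, so is $dc\circ h$. It remains to show that $c\circ\Theta$ is $N$-spread.

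By Proposition \ref{generic}(2) and Lemma \ref{push}(3), each value of $c\circ\Theta$ is a sum of boundedly many terms
\[
\pm\,\omega_0\,g'\,\omega_r\,m,\qquad g'=a_{S\setminus U}\,g,\quad m=c(\Phi^{(r)}\tau).
\]
Here $g$ is $r$-generic, and $m$ is moderate and independent of $(\omega_0,\omega_r)$. Such a term has profile $\mu_0g'\mu_r\varphi_m$. We claim that the operator $\mu_0g'\mu_r$ is exponentially close to $\Pi_N$. Granting this, the sum of the polynomially many functions $\Pi_N\varphi_m$ serves as $\psi$.

Put $\Gamma=g'G_{T_r}g'^{-1}$. The claim amounts to $\Pi_{N\setminus S}\Pi_\Gamma\approx\Pi_N$, where $\approx$ denotes an error exponentially small in $n$. Partition $S$ into $U$ and singletons. Then $g'$ is a product of $r$-generic elements $g_\alpha\in G_{\hat\alpha}$, one for each piece $\alpha$. Proposition \ref{indep} applies to
\[
K_1=G_{Z(\alpha)\cup Y_r}\leqslant G_{N\setminus S},\qquad K_2=g_\alpha G_{Z_r(\alpha)\cup Y_r}g_\alpha^{-1}\leqslant\Gamma .
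\]
Its constants are uniform, since only finitely many $g_\alpha$ occur up to relabelling. For any $S'\supseteq N\setminus S$, this and Corollary \ref{overlap} give
\[
\Pi_{S'}\Pi_\Gamma=\Pi_{S'}\Pi_{K_1}\Pi_{K_2}\Pi_\Gamma\approx\Pi_{S'}\Pi_{\hat\alpha\cup Y_r}\Pi_\Gamma\approx\Pi_{S'\cup\alpha}\Pi_\Gamma .
\]
Starting from $S'=N\setminus S$ and adding the pieces one by one proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{spread}}
We induct on $j$, for all sequences at once. Let $s$ bound the size of supports in degrees at most $j$, and put $R_0=s+j+3$. Split $N$ into $R$ blocks of nearly equal size, where the constant $R$ is so large that Lemma \ref{kill} applies to any union of $R_0$ blocks. For a set $J$ of blocks, write $N_J$ for their union.

Suppose that $|J|>R_0$, and fix a block $i_0\in J$. We will show that
\begin{equation}\label{inj}
\mathcal H^j(N_J)\longrightarrow\bigoplus_{i\in J\setminus\{i_0\}}\mathcal H^j(N_{J\setminus\{i\}})
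\end{equation}
is injective. Iterating, $\mathcal H^j(N)$ injects into the sum of the $\mathcal H^j(N_J)$ with $|J|=R_0$. By Lemma \ref{kill} this injection is zero, and the theorem follows.

Consider the double complex
\[
\mathcal A^{p,q}=\bigoplus_{I\subseteq J\setminus\{i_0\},\ |I|=p}\mathcal C^q(N_{J\setminus I}),\qquad p,q\geqslant0,
\]
whose horizontal maps are alternating sums of restrictions. The sets $N_{J\setminus I}$ have size comparable to $n$, so the columns have no cohomology in degrees $q<j$ by induction. Hence the kernel of \eqref{inj} is the $j$th cohomology of the total complex. It suffices to prove that the rows $q\leqslant j$ are exact in degrees $p\leqslant j$.

Such a row is a direct sum over the sets $D\subseteq J$ with $|D|\leqslant s$. The summand for $D$ comes from the $q$-cells whose support meets exactly the blocks in $D$. Let $\mathcal M$ be the group of moderate random $M$-valued functions on these cells, and put $\Xi=J\setminus(D\cup\{i_0\})$. The summand is
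\[
\bigoplus_{I\subseteq\Xi,\ |I|=p}\mathcal M/\mathcal W_I,
\]
where $\mathcal W_I$ consists of the $N_{J\setminus I}$-spread functions. These subgroups increase with $I$. By Lemma \ref{meet}, they satisfy $\mathcal W_I\cap\mathcal W_{I'}=\mathcal W_{I\cap I'}$.

Call a subgroup of $\mathcal M$ \emph{solid} if, whenever it contains $c$, it contains every $c'$ with $|c'|_x\leqslant C|c|_x$ for all $x$ and all outcomes. Each $\mathcal W_I$ is solid. Suppose that $|c|_x\leqslant C(|c'|_x+|c''|_x)$ throughout. Cutting $c$ along the random set $\{x\mid |c'|_x\geqslant|c''|_x\}$ writes it as a sum of two functions. Both are dominated by $c$, one by $c'$ and the other by $c''$. It follows that the solid subgroups form a distributive lattice under sum and intersection.

Filter $\mathcal M$ by a maximal chain in the finite lattice generated by $0$, $\mathcal M$ and the $\mathcal W_I$. On each graded piece, every $\mathcal W_I$ induces either zero or everything. By distributivity, the sets $I$ of the second kind are closed under intersection. So either there are none, or they are the supersets of some $I_0$.

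The corresponding graded piece of our complex is thus the acyclic Koszul complex on all subsets of $\Xi$, possibly divided by its subcomplex on the supersets of $I_0$. That subcomplex is acyclic unless $I_0=\Xi$, in which case it is concentrated in degree $|\Xi|$. So cohomology can occur only in degree $|\Xi|-1$, which exceeds $j$. \qed

\section{Expansion of covers}

\subsection{A majority vote}
We keep the modules $M$ and the resolution $P=P(N)$ of Section \ref{random}, but $X$ is now transitive.

\begin{prop}\label{half}
For every $j$ there is $C$ such that the following holds for all large $n$ and all $X$ and $M$. For every $j$-cochain $c$ with $|c|\leqslant|X|/n^C$, there is $b$ with
\[
|b|\leqslant n^C|c|,\qquad|c-db|\leqslant\max\{n^C|dc|,\ |c|/2\}.
\]
\end{prop}
\begin{proof}
Otherwise, for each $\nu$ there is a counterexample with $C=\nu$ and $n\geqslant\nu$. Use this sequence in Section \ref{random}, with $w=|c|$. Since $b=0$ fails, we have $|dc|<n^{-\nu}w$, and so $dc$ is $N$-spread. Invariant functions on $X$ are constant, and $|X|\geqslant n^\nu w$. So the profile of any $N$-spread cochain satisfies
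\begin{equation}\label{tiny}
\|\varphi\|_2^2\leqslant n^{-C}w\qquad\text{for every }C .
\end{equation}

Define finite sets $V(g\tau)=gV(\tau)\subseteq G_N$ inductively, letting $V(\tau)$ be the union of $\{1\}$ and the sets $V(\xi)$ for the terms $\xi$ of $\partial\tau$. Let $v$ bound their size in degrees at most $j$. Let $\Delta$ be the simplex on $v(j+1)+1$ ordered vertices.

\emph{Independent copies.} An equivariant cochain $\beta$ on $P\otimes C_*(\Delta)$ is a family of cochains $\beta_u$ on $P$, indexed by the faces $u$ of $\Delta$. Let $\bar c$ be the pullback of $c$ along the augmentation $\varepsilon$ of $C_*(\Delta)$. We construct a moderate random $\beta$ of degree $j-1$ such that, for $\zeta=\bar c-d\beta$, every $\zeta_u$ is $N$-spread.

We have $\zeta_u=\eta_u-d\beta_u$. Here $\eta_u=c$ if $u$ is a vertex, and otherwise $\eta_u$ is a signed sum of the $\beta_{u'}$ over the facets $u'$ of $u$. In the second case, $d\eta_u$ is a signed sum of the $\zeta_{u'}$. So by induction on $\dim u$, the cochain $d\eta_u$ is $N$-spread, and Theorem \ref{spread} supplies $\beta_u$.

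Only the joint law of $\beta_u$ and $\eta_u$ matters. We may therefore take $\beta_u$ conditionally independent of all earlier choices, given $\eta_u$. Then $\zeta_u$ and $\zeta_{u'}$ are independent whenever $u$ and $u'$ are disjoint.

\emph{The vote.} As in Section \ref{natural}, choose a natural diagonal $\delta\colon P\to P\otimes P$ with $(\id\otimes\varepsilon)\delta=\id$. This is possible because the kernel of $\id\otimes\varepsilon$ is acyclic. Each $\delta(\tau)$ has boundedly many terms $g'\tau'\otimes\xi$. The elements $h^{-1}g'$ with $h\in V(\xi)$ lie in a ball $\mathcal B\subseteq G_N$ of bounded radius, and $|\mathcal B|$ is polynomial in $n$.

For $y\in X$ and a face $u$ of dimension at most $j$, put
\[
s(y,u)=\sum_{\gamma\in\mathcal B}|\zeta_u|_{\gamma^{-1}y}.
\]
Let $u(y)$ be a face that maximises $s(y,\cdot)$. For $x\in X$, define a $\Z$-linear chain map $\theta_x\colon P\to C_*(\Delta)$ in degrees at most $j$ as follows. Given $\xi=g\tau$, take the first vertex of $\Delta$ that lies in none of the faces $u(h^{-1}x)$ with $h\in V(\xi)$. Let $\theta_x(\xi)$ be this vertex if $\xi$ has degree $0$, and otherwise the cone on $\theta_x(\partial\xi)$ with this apex.

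Then $\theta_x$ preserves augmentations, has bounded size, and satisfies $\theta_{gx}(g\xi)=\theta_x(\xi)$. By induction, every face occurring in $\theta_x(\xi)$ is disjoint from $u(h^{-1}x)$ for some $h\in V(\xi)$.

For a cochain $\alpha$ on $P\otimes C_*(\Delta)$, define an equivariant cochain on $P$ by
\[
(\theta^*\alpha)(\xi)_x=\alpha\big((\id\otimes\theta_x)\delta\xi\big)_x .
\]
The map $\theta^*$ commutes with $d$, and $\theta^*\bar c=c$. So $b=\theta^*\beta$ is moderate and $c-db=\theta^*\zeta$.

Each contribution to $(\theta^*\zeta)(\tau)_x$ has the form $\pm\zeta_u(g'\tau')_x$, where $u$ is disjoint from $u(y)$ for some $y=h^{-1}x$ with $h^{-1}g'\in\mathcal B$. Its norm is at most $s(y,u)$, which is at most $s(y,u(y))$. Hence, for some $C_0$,
\[
|c-db|\leqslant n^{C_0}\sum_{u\cap u'=\emptyset}\ \sum_{y\in X}\sqrt{s(y,u)\,s(y,u')}.
\]
Independence and Cauchy--Schwarz now give
\[
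\EE|c-db|\leqslant n^{C_0}|\mathcal B|^2\sum_{u\cap u'=\emptyset}\|\varphi_{\zeta_u}\|_2\,\|\varphi_{\zeta_{u'}}\|_2 .
\]
By \eqref{tiny}, this is eventually less than $w/8$. By Markov's inequality, some outcome has $|b|\leqslant n^{C_1}w$ and $|c-db|\leqslant w/2$, with $C_1$ independent of $\nu$. For $\nu>C_1$ this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $G=\Aut(F_n)$. Apply Proposition \ref{half} repeatedly, replacing $c$ by $c-db$. This does not change $dc$, and it halves the norm until the norm is at most $n^C|dc|$. The process stops because non-zero cochains have norm at least $1$. The corrections have total norm at most $2n^C|c|$. This proves the desired inequalities for the resolution $P$, with $K=2n^C$.

Now take $X=G/H$ and $M=\Z G\otimes_{\Z H}A$. Then $C^*_c(B_H;A)$ is isometric to $\Hom_G(P',M)$, where $P'$ is the cellular chain complex of the universal cover of $B$. Choose homotopy equivalences $f\colon P\to P'$ and $f'\colon P'\to P$, and a homotopy $h$ with $\id-ff'=\partial h+h\partial$. They are given by finite matrices over $\Z G$, so their operator norms on cochains are bounded independently of $H$ and $A$. If $b$ corrects $f^*c$, then
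\[
c-d(f'^*b+h^*c)=f'^*(f^*c-db)+h^*dc .
\]
This proves the theorem for $\Aut(F_n)$.

For $\Out(F_n)$, fix $n\geqslant n_k$ and use Hamming norms. Consider a sequence of transitive sets $X_\nu$, modules $M_\nu$ and numbers $w_\nu>0$ with $|X_\nu|/w_\nu\to\infty$. Let $M^\flat$ be the module of sequences of norm $O(w_\nu)$ modulo those of norm $o(w_\nu)$.

For either group, the conclusion of the theorem in degree $j$ is equivalent to the vanishing of $H^j(G;M^\flat)$ for all such sequences. One implication is immediate. For the other, a sequence of counterexamples to the halving inequality, with constants tending to infinity, gives a non-zero class; and the halving inequality can be iterated as above.

The Lyndon--Hochschild--Serre spectral sequence for $F_n\trianglelefteq\Aut(F_n)$ gives an exact sequence
\[
H^{j-2}\big(\Out(F_n);\Hom(\Z^n,M^\flat)\big)\to H^j(\Out(F_n);M^\flat)\to H^j(\Aut(F_n);M^\flat).
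\]
The module $\Hom(\Z^n,M^\flat)$ is of the same kind as $M^\flat$, with summands $\Hom(\Z^n,A_x)$ carrying the Hamming norm. Induction on $j$ completes the proof. \qed

\subsection{Proof of Corollary \ref{cor}}
Part (2) and the first assertion of (1) are Theorem \ref{main} applied to cocycles. For the second assertion, suppose first that $|dc|\leqslant[G:H]/K$. The theorem applied to $dc$ gives $b$ with $db=dc$ and $|b|\leqslant K|dc|$, so $c-b$ is a cocycle. Otherwise $|c|$ is itself at most a constant times $|dc|$, since the number of cells is proportional to $[G:H]$.

For (3) we use Gromov's overlap theorem in the form of \cite{DKW}. It states that a finite $k$-complex has the overlap property if, over $\mathbb F_2$, it satisfies linear cofilling inequalities in degrees $1,\dots,k$, has cosystoles of linear size in degrees $0,\dots,k-1$, and is sufficiently sparse locally. The first two conditions follow from (1). The third holds for large index, because the covers have bounded degree. For bounded index the assertion is trivial. \qed

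\end{document}
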